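\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathbb G}
\newcommand{\I}{\mathbb I}
\newcommand{\J}{\mathbb J}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\sP}{\mathscr P}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Cl}{\mathrm{Cl}}
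\newcommand{\tp}{\mathrm{top}}
\newcommand{\res}{\mathrm{res}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title[The Gross-Kohnen-Zagier formula at arbitrary level]{The Gross-Kohnen-Zagier formula for Heegner-Drinfeld cycles at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_2$ over a global function field $F$. Howard and Shnidman computed the pairing between the $\pi$-isotypic parts of the Heegner-Drinfeld cycles attached to two quadratic extensions of $F$, assuming that $\pi$ and both extensions are everywhere unramified.

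We prove such a formula for every $\pi$, every pair of separable quadratic extensions, every quaternion algebra, and every number of legs, in all characteristics. We also show that, at the level of a newform, the classes of all these cycles lie on one line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be the function field of a smooth, projective, geometrically connected curve $X$ over a field $k$ with $q$ elements. A quadratic extension of $F$ determines a Heegner-Drinfeld cycle on the moduli stack of $\PGL_2$-shtukas with $r$ legs. Building on work of Yun and Zhang \cite{YZ1}, Howard and Shnidman \cite{HS} expressed the pairing of the $\pi$-isotypic parts of two such cycles as the $r$-th derivative of a product of two toric periods.

In their theorem $r$ is even, and $\pi$ and both extensions are unramified. Its model, the theorem of Gross, Kohnen and Zagier \cite{GKZ}, concerns $r=1$, ramified extensions, and newforms of any level. The purpose of this paper is to prove the formula with no restriction on the ramification or on $r$.

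\subsection{Statement of the results}

Let $K_1$ and $K_2$ be separable quadratic field extensions of $F$. They may be wildly ramified, constant, or isomorphic to each other. Let $K_3\subset K=K_1\otimes_FK_2$ be the subalgebra fixed by the product of the two conjugations, and put $K_0=F\oplus F$. Write $T_i$ for the torus $K_i^\times/F^\times$, and $\eta$ for the quadratic character of $T_3(\A)$ attached to $K/K_3$. We view $T_0$ as the diagonal torus of $G_0=\PGL_2$, and embed $T_3$ in $G_0$ by fixing an $F$-basis of $K_3$.

Let $\Sigma$ be a finite set of places, of either parity. Let $\B=\prod' B_v$ be the quaternion algebra over $\A$ ramified exactly at $\Sigma$, and put $\G=\B^\times/\A^\times=\prod'G_v$. Suppose we are given embeddings
\[
\alpha_1:K_1\otimes\A\to\B,\qquad \alpha_2:K_2\otimes\A\to \B .
\]
Let $r\ge 0$ satisfy $r\equiv|\Sigma|\pmod 2$, let $U\subset\G$ be a compact open subgroup, and let $C\subset X$ be a sufficiently small open subset. In \S\ref{ss:shtukas} we recall the stack of shtukas $\Sht^r_U\to C^r$, of dimension $2r$, and its $r$-dimensional Heegner-Drinfeld cycles $Z^r_U(\alpha_i)$.

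Let $\pi$ be any cuspidal automorphic representation of $G_0(\A)$. Let $\pi^\B$ be its Jacquet-Langlands transfer to $\G$, taken to be $0$ if there is none. Let $\rho$ be the rank two local system of weight one attached to $\pi$, and let $M$ be the geometric $H^1$ of its middle extension to $X$. Put
\[
\sL(\pi,s)=q^{\frac{\dim M}{2}(s-\frac12)}L(\pi,s),\qquad
\sL_r(\pi)=(\log q)^{-r}\frac{d^r}{ds^r}\sL(\pi,\tfrac12+2s)\Big|_{s=0}.
\]

We show in \S\ref{s:cohomology} that each Heegner-Drinfeld cycle has a $\pi$-isotypic cohomology class
\[
[Z_U^r(\alpha)]_\pi\in(\pi^\B)^U\otimes M^{\otimes r}.
\]
This space is the image of the $\pi$-part of $H_c^{2r}(\Sht^r_U)$ in the cohomology with supports proper over $C^r$. It therefore carries a canonical intersection pairing: lift one class to compact supports, and take its cup product with the other. No integral model has to be chosen, and in the unramified case this is the pairing of \cite{HS}. For a left $U$-invariant function $f\in C_c^\infty(\G)$, define
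\[
\I_r(\pi,f)=\sum_{g\in U\backslash\G}f(g)\,\big\langle [Z^r_U(\alpha_1)]_\pi,\,[Z_U^r(g\alpha_2g^{-1})]_\pi\big\rangle .
\]
This does not depend on $U$ or $C$.

On the analytic side, a form $\phi\in\pi$ has periods
\[
\sP_0(\phi,s)=\int_{[T_0]}\phi(t)|t|^{2s}\,dt,\qquad \sP_3(\phi,\eta)=\int_{[T_3]}\phi(t)\eta(t)\,dt .
\]
By Hecke theory the quotient $\sP_0(\phi,s)/\sL(\pi,\frac12+2s)$ is entire. Call its value at $s=0$ the normalized period $\sP_0^\natural(\phi)$. For $f'\in C_c^\infty(G_0(\A))$, put
\[
\J^\natural(\pi,f')=\sum_\phi\frac{\sP_0^\natural(\pi(f')\phi)\,\sP_3(\overline\phi,\eta)}{\langle\phi,\phi\rangle_{\rm Pet}},
\]
where $\phi$ runs over an orthogonal basis of $\pi$. Following Jacquet \cite{Jac}, we say that $f$ and $f'$ \emph{match} if they have the same local orbital integrals; see \S\ref{ss:orbital}.

\begin{bigtheorem}\label{thm:A}
For every $\pi$, every $r\equiv|\Sigma|\pmod 2$, and all matching functions $f$ and $f'$,
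\[
\I_r(\pi,f)=\sL_r(\pi)\cdot\J^\natural(\pi,f').
\]
\end{bigtheorem}

The proof shows that $\I_r(\pi,\cdot)$ is determined by its values on functions that have a match.

Under the hypotheses of \cite{GKZ} the test functions can be removed. Let $N$ be the conductor of $\pi$, and assume that $\Sigma=\emptyset$, that no place ramifies in both $K_1$ and $K_2$, and that every $v\mid N$ splits in both. Take $U=U_0(N)$, with volume $1$. Choose each $\alpha_i$ to carry the maximal order into $M_2(\co_v)$ for all $v$, and to be diagonal for $v\mid N$. Choose $b\in\GL_2(\A)$ so that the columns of $b_v$ are a basis of $\co_{K_3,v}$. For $v\mid N$ we take this basis to be the two idempotents, ordered as in \eqref{eq:inv}.

\begin{bigtheorem}\label{thm:B}
In this situation, if $\phi\in\pi$ is a newform and $r$ is even, then
\[
\big\langle [Z^r_U(\alpha_1)]_\pi,[Z^r_U(\alpha_2)]_\pi\big\rangle
=(\log q)^{-r}\frac{d^r}{ds^r}\,\frac{q^{s\deg N}\sP_0(\phi,s)\,\sP_3(\overline{\pi(b)\phi},\eta)}{\langle\phi,\phi\rangle_{\rm Pet}}\,\Big|_{s=0}.
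\]
\end{bigtheorem}

When $N=0$ and both extensions are unramified, this is \cite[Theorem A]{HS}.

Gross, Kohnen and Zagier also proved that the isotypic parts of all Heegner points are collinear. We return to the general situation to state the analogue.

\begin{bigtheorem}\label{thm:C}
There are tensors $z_\pi^r\in M^{\otimes r}$, depending only on $\pi$, with $\langle z^r_\pi,z^r_\pi\rangle=\sL_r(\pi)$ and with the following property. For every embedding $\alpha$ of a separable quadratic extension there is a vector $w_U(\alpha)\in(\pi^\B)^U$, independent of $r$, such that
\[
[Z_U^r(\alpha)]_\pi=w_U(\alpha)\otimes z_\pi^r .
\]
The intersection pairing is the tensor product of the cup product pairing on $M^{\otimes r}$ with a pairing on $(\pi^\B)^U$ that does not depend on $r$.
\end{bigtheorem}

In particular, if $(\pi^\B)^U$ is a line, then the classes attached to all orders in all quadratic extensions are proportional.

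\subsection{Earlier work, and the method of proof}

Hao Li \cite{Li} extended \cite{HS} to squarefree level and to odd $r$. He works in odd characteristic, with \'etale covers, and each place of the level must be split in both covers or inert in both. The case of ramified covers is left open there.

For a single extension, the self-intersection formula of \cite{YZ1,YZ2} has been extended by Bieker \cite{Bie} to arbitrary conductor, in odd characteristic and under a Heegner hypothesis. Qiu \cite{Qiu} treats a single extension in general when $r\le1$. These formulas concern the base change $L$-function, and are not special cases of Theorem \ref{thm:A}.

The proofs in \cite{YZ1,YZ2,HS,Li,Bie} require the exact contribution of each bad place. Our proof avoids computing it. Theorem \ref{thm:C} reduces Theorem \ref{thm:A} to the single case $r=\mathrm{ord}_{s=1/2}L(\pi,s)$. We then construct a smooth, non-proper model of $\Sht^r_U$ in which the first cycle is proper and the second never reaches a bad fiber. The intersection number on this model is computed by the method of \cite{HS}. It differs from the canonical pairing by terms involving Heegner-Drinfeld classes with fewer legs. These classes need not vanish, since Frobenius is not known to act semisimply on $M$. They do vanish in the Frobenius coinvariants, and this is enough.

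Several ideas are borrowed. The description of Heegner-Drinfeld classes by a Clifford relation and partial Frobenius invariance is due to Yun and Zhang, in unpublished work announced in \cite[\S1.3]{YZ2}. It was developed at unramified level by Liu and Wang \cite{LW,Wan}, and parts (a) and (b) of Proposition \ref{prop:clifford} are essentially in \cite{LW}. Proposition \ref{prop:structure} adapts arguments of V.~Lafforgue, Xue and Zhu \cite{VLaf,Xue1,Xue2,LZ}; we prove it because our stacks are not among theirs. For $r=1$, the observation that the terms at bad places vanish on the $\pi$-part is used in \cite{YZZ,Qiu}. At split places our model resembles that of \cite{Bie}.

Theorem \ref{thm:C} is a statement in cohomology, not in Chow groups. We do not treat the modularity of the generating series of cycles, and we do not compare our pairing with those on the integral models of \cite{Li,Bie}.

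\subsection{Notation}

Fix $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$, with $\ell\nmid q$. Cohomology is taken over $\bar k$. For a stack that is not quasi-compact, cohomology with compact supports is the colimit over quasi-compact open substacks. Tate twists are dropped except when we discuss weights.

The letter $S$ denotes a nonempty finite set of places containing $\Sigma$. Outside $S$ we require that $\pi$ and the $K_i$ are unramified, that $U$ is maximal, and that the $\alpha_i$ and the basis of $K_3$ are integral. Put $C=X\smallsetminus S$. A function on $G_S=\prod_{v\in S}G_v$ or on $G_0(F_S)$ is extended to the adeles by the unit function outside $S$. The group $\co_{K_i,v}^\times/\co_v^\times\subset T_i(F_v)$ has volume $1$. A bar denotes conjugation in a quadratic algebra.

Let $\sH$ be the spherical Hecke algebra away from $S$. It has a basis $\{f_D\}$ indexed by the effective divisors on $C$, where $f_D$ is the characteristic function of the image of the integral matrices whose determinant has divisor $D$. For a closed point $u$ we write $T_u=f_u$. Let $\m\subset\sH$ be the kernel of the character $\lambda_\pi$ attached to $\pi$. A statement holds for \emph{sufficiently divisible} $h$ if it holds for all $h\in h_0(1+\m)$, for some $h_0\in1+\m$.

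By the Langlands correspondence \cite{LLaf}, every $\pi_v$ is tempered, and $\rho$ is irreducible and pure, with $\Frob_u$ of trace $\lambda_\pi(T_u)$ and determinant $q^{\deg u}$. Moreover $\theta=q\,\Frob^{-1}$ is an isometry of $M$, and
\begin{equation}\label{eq:L}
\sL(\pi,\tfrac12+2s)=\det(q^s-q^{-s}\theta\mid M).
\end{equation}

\section{Quaternion algebras and Clifford algebras}

\subsection{Invariants of double cosets}

We recall some results of \cite[\S2]{HS}, which hold over any field. A quaternion algebra with embeddings of $K_1$ and $K_2$ has an invariant $\xi\in K_3$ of trace $1$. The triple is called \emph{regular} if $\xi$ is a unit, and this happens exactly when the two subalgebras generate. Regular triples have no automorphisms and are classified by $\xi$.

For $g\in G_v$, let $\inv(g)\in K_{3,v}$ be the invariant of $(B_v,\alpha_1,g\alpha_2g^{-1})$. If both algebras are split and embedded diagonally, then for one ordering of the factors of $K_{3,v}$ we have
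\begin{equation}\label{eq:inv}
\inv\begin{pmatrix}a&b\\c&d\end{pmatrix}=\frac{(ad,\,-bc)}{ad-bc}.
\end{equation}
Thus, on the regular locus of $G_v$, the map $\inv$ is a submersion whose fibers are free orbits of $T_1(F_v)\times T_2(F_v)$.

An element $\gamma\in\GL_2(F_v)$ is an isomorphism $K_{3,v}\to F_v^2$, and so has the form $z\mapsto(\Tr(az),\Tr(cz))$ with $a,c\in K_{3,v}$. Put
\[
\inv(\gamma)=\frac{a\bar c}{a\bar c-\bar ac},\qquad \Omega_s(\gamma)=|\Nm(c/a)|_v^{s}\,\eta_v(c),
\]
the latter when $\inv(\gamma)$ is a unit. On the regular locus of $G_0(F_v)$ the map $\inv$ is again a submersion. Its fibers are free orbits of $T_0(F_v)\times T_3(F_v)$, and every unit of trace $1$ occurs. We have
\[
\Omega_s(t_0^{-1}\gamma t_3)=|t_0|^{2s}\eta_v(t_3)\,\Omega_s(\gamma),
\]
and for regular $\gamma\in G_0(F)$ the product of the $\Omega_s(\gamma)$ over all places is $1$.

\subsection{Twisted traces}

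In this subsection $M$ is any nondegenerate quadratic space over $\Lambda$, of dimension $n$, and $\theta$ is any isometry. Let $r_0$ be the multiplicity of $1$ as a root of the characteristic polynomial of $\theta$. Let $\Cl$ be the Clifford algebra, with relations $mm'+m'm=2(m,m')$.

A \emph{$\theta$-trace} is a linear form $z$ on $\Cl$ such that
\[
z(ma)=(-1)^{|a|}z(a\,\theta(m))
\]
for all $m\in M$ and homogeneous $a\in\Cl$. Composing $z$ with multiplication gives a linear form on $M^{\otimes r}$, which we regard as a tensor $z^r\in M^{\otimes r}$.

\begin{proposition}\label{prop:clifford}\
\begin{enumerate}[(a)]
\item The $\theta$-traces form a line, and each $z^r$ is fixed by $\theta$.
\item This line has a generator satisfying
$\sum_r\langle z^r,z^r\rangle\,t^r/r!=\det(e^t-e^{-t}\theta)$.
\item If $r<r_0$, then $z^r\in(\theta^d-1)M^{\otimes r}$ for every integer $d\neq0$.
\end{enumerate}
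\end{proposition}

\begin{proof}
Choose an orthonormal basis $m_1,\dots,m_n$, with monomials $m_I$. Let $\tp(a)$ be the coefficient of $m_1\cdots m_n$ in $a$. This is a $1$-trace. If $i\notin I$ then $2m_I$ is the supercommutator of $m_i$ and $m_im_I$, so every $1$-trace is a multiple of $\tp$.

Let $\theta=\theta_s\exp(N)$ be the Jordan decomposition, and view $N\in\mathfrak{so}(M)$ as a quadratic element of $\Cl$. By the Cartan-Dieudonn\'e theorem, $\theta_s$ is a product of at most $n-r_0$ reflections. The product $g_s\in\Cl$ of the corresponding vectors commutes with $N$, and $g=\exp(N)g_s$ satisfies $gm=(-1)^{|g|}\theta(m)g$. Hence the $\theta$-traces are the multiples of
\[
z(a)=\tp(ag).
\]
Applying the defining relation $r$ times shows that $z^r$ is fixed by $\theta$. This proves (a). Note that $z^r$ is nonzero for only one parity of $r$.

For (b), define endomorphisms of $\Cl$ by $L_m(a)=ma$ and $R_m(a)=\sqrt{-1}\,(-1)^{|a|}am$. These generate two anticommuting actions of $\Cl$. The supertrace $\mathrm{str}(L_xR_y\theta)$ is a $\theta$-trace in each of $x$ and $y$, so it equals $c\,z(x)z(y)$ for a constant $c$. The operator
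\[
\Omega=-\sqrt{-1}\,\sum_iL_{m_i}R_{m_i}
\]
multiplies $m_I$ by $n-2|I|$. Therefore $\mathrm{str}(e^{t\Omega}\theta)=\det(e^t-e^{-t}\theta)$. On the other hand, expanding $\Omega^r$ gives
\[
\mathrm{str}(\Omega^r\theta)=(-\sqrt{-1})^r(-1)^{r(r-1)/2}\,c\,\langle z^r,z^r\rangle .
\]
The scalar in front depends only on the parity of $r$. Rescaling $z$ proves (b).

For (c), let $a$ be a product of $r<r_0$ vectors, so that $\tp(ag_s)=0$. By the Jacobson-Morozov theorem there is an $H\in\mathfrak{so}(M)$ with $[H,N]=2N$. Since $[N,HN^{j-1}]=-2N^j$, we may write $\exp(N)-1=[N,x]$ with $x\in \Cl$. Then
\[
z(a)=\tp(a[N,x]g_s)=-\tp([N,a]xg_s),
\]
so $z^r\in N\cdot M^{\otimes r}$. As $z^r$ is fixed by $\theta_s$, it lies in $N\cdot(M^{\otimes r})^{\theta_s}$. On $(M^{\otimes r})^{\theta_s}$ the operators $N$ and $\theta^d-1$ have the same image.
\end{proof}

\section{The analytic calculation}

\subsection{Orbital integrals}\label{ss:orbital}

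Let $\xi\in K_{3,v}^\times$ have trace $1$. Choose $g\in G_v$ and $\gamma\in G_0(F_v)$ with invariant $\xi$, and put
\[
O(\xi,f_v)=\iint f_v(t_1^{-1}gt_2)\,dt_1dt_2,\qquad
O(\xi,f_v',s)=\iint(f'_v\Omega_s)(t_0^{-1}\gamma t_3)\,dt_0dt_3 .
\]
If there is no such $g$, the first integral is $0$ by convention. We say that $f_v$ and $f'_v$ \emph{match} if $O(\xi,f_v)=O(\xi,f'_v,0)$ for all $\xi$. Pure tensors match if they match at every place. Because the invariant maps are submersions, every $f_v$ with regular support matches some $f'_v$ with regular support.

For a divisor $E$ of $K_3$ prime to the ramification of $\eta$, put
\[
\Xi(E,s)=\sum_{\substack{E_1+E_2=E\\E_1,E_2\ge0}}\eta(E_2)\,q^{s(\deg E_1-\deg E_2)},
\]
with degrees taken over $k$. Let $\dd$ be the different of $K_3/F$.

\begin{lemma}\label{lem:FL}
Suppose that at least one of $K_1$, $K_2$ is unramified at $v$, and that the basis of $K_3$ is a basis of $\co_{K_3,v}$. Let $D$ be an effective divisor supported at $v$, and let $E$ be the part of $\mathrm{div}(\xi)+D+\dd$ above $v$.
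\begin{enumerate}[(a)]
\item $O(\xi,f_{D,v},s)=\eta_v(\dd)\,\Xi(E,s)$.
\item Suppose that $B_v=M_2(F_v)$, that both $\alpha_i$ carry the maximal order into $M_2(\co_v)$, and that $D=0$. Then the characteristic function of $\PGL_2(\co_v)$ has orbital integral $\Xi(E,0)$ on $G_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $\gamma$ is integral exactly when $a,c\in\dd^{-1}$, and $a\bar c-\bar ac$ generates $\det(\gamma)\dd^{-1}$. So the integral in (a) is a sum over the pairs of integral ideals $(a\dd,\bar c\dd)$ whose product has divisor $E$. If these ideals have divisors $E_1$ and $E_2$, then $\Omega_s(\gamma)$ is $\eta_v(\dd)$ times the corresponding term of $\Xi(E,s)$.

For (b), let $\co_{K,v}=\co_{K_1,v}\otimes\co_{K_2,v}$ act on $M_2(\co_v)$ by left and right multiplication. This is a free module of rank one; let $g_0$ be a generator. By the proof of \cite[Proposition 2.3]{HS}, there is a $\delta\in K_{3,v}$ such that $g=z\cdot g_0$ satisfies
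\[
\det g=\Tr(\delta\,\Nm_{K/K_3}z),\qquad \inv(g)\det g=\delta\,\Nm_{K/K_3}z.
\]
The determinant is a unimodular form and $K/K_3$ is unramified at $v$, so $\delta$ generates $\dd^{-1}$.

The orbital integral counts the $g\in\GL_2(\co_v)$ of invariant $\xi$, modulo $\co_{K_1,v}^\times\times\co_{K_2,v}^\times$. The map $g\mapsto z\co_{K,v}$ sends these to the integral ideals of norm $\xi\dd$. It is surjective because units are norms. It is injective because a unit lying in $K_{1,v}^\times K_{2,v}^\times$ is a product of units, one of the two algebras being unramified. The number of such ideals is $\Xi(E,0)$.
\end{proof}

In particular, the unit functions match outside $S$.

\subsection{Spectral decomposition}

Let $f'_S$ have regular support. For $h\in\sH$ put
\[
\J(h,s)=\sum_\xi O(\xi,f'_S,0)\,O(\xi,h,s).
\]
Here $\xi$ runs over the trace one elements of $K_3^\times$, and the second factor is a product over the places outside $S$. The sum is finite.

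\begin{proposition}\label{prop:spectral}
For sufficiently divisible $h$ we have $\J(h,s)=\sL(\pi,\frac12+2s)\,u(s)$, where $u$ is entire and $u(0)=\J^\natural(\pi,f'_S)$.
\end{proposition}

\begin{proof}
Put $f'_s=f'_S\Omega_0/\Omega_s$. This is a Laurent polynomial in $q^s$ whose coefficients are test functions, and $O(\xi,f'_s,s)=O(\xi,f'_S,0)$. Unfolding gives
\[
\J(h,s)=\int_{[T_0]\times[T_3]}\ \sum_{\gamma\in G_0(F)}(f'_s\otimes h)(t_0^{-1}\gamma t_3)\,|t_0|^{2s}\eta(t_3)\,dt_0dt_3 .
\]
This converges absolutely, because only finitely many orbits contribute and they are closed and free.

Fix a level under which all coefficients of $f'_s$ are bi-invariant. At this level the $L^2$-spectrum consists of finitely many discrete representations and finitely many Eisenstein families. On each family $\sH$ acts through a finite homomorphism to a ring of Laurent polynomials. The kernel of this homomorphism is not contained in $\m$, since $\rho$ is irreducible. By strong multiplicity one, any sufficiently divisible $h$ therefore acts as the projection to $\pi$. For such $h$,
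\[
\J(h,s)=\sum_\phi\frac{\sP_0(\pi(f'_s)\phi,s)\,\sP_3(\overline\phi,\eta)}{\langle\phi,\phi\rangle_{\rm Pet}},
\]
and the claim follows from the definition of $\sP_0^\natural$.
\end{proof}

The next lemma will let us remove the condition of regular support.

\begin{lemma}\label{lem:integrable}
Let $\sigma$ be an irreducible tempered representation of $G_S$ or of $G_0(F_S)$. Let $\ell$ and $\ell'$ be linear forms on $\sigma$ and $\sigma^\vee$ that transform by unitary characters of maximal tori $T$ and $T'$. Then the distribution $f\mapsto\sum_\phi\ell(\sigma(f)\phi)\ell'(\phi^\vee)$, summed over a pair of dual bases, is given by a locally integrable function.
\end{lemma}

\begin{proof}
The space of forms transforming by a character $\chi^{-1}$ of $T$ has dimension at most one, and is spanned by the forms $\phi\mapsto\int_T\langle\sigma(t)\phi,\phi_1\rangle\chi(t)\,dt$. See \cite{Wal}, and \cite{Qiu} for function fields. The same holds for $T'$. So the distribution is
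\[
f\mapsto\int_T\int_{T'}\int f(g)\,m(tgt')\chi(t)\chi'(t')\,dg\,dt'dt
\]
for some matrix coefficient $m$. Let $\Xi_{\rm HC}$ be the Harish-Chandra function. Its doubling identity bounds $\int|f(g)m(tgt')|\,dg$ by a multiple of $\Xi_{\rm HC}(t)\Xi_{\rm HC}(t')$. This is integrable on $T\times T'$, and Fubini's theorem applies.
\end{proof}

\section{The cohomology of moduli spaces of shtukas}\label{s:cohomology}

\subsection{Shtukas and Heegner-Drinfeld cycles}\label{ss:shtukas}

We describe $\PGL_2$-bundles by Azumaya algebras, which lets us treat all $\Sigma$ at once. Let $R$ be a $k$-algebra, and write ${}^\tau$ for pullback by the Frobenius of $R$. A \emph{modification} $\cA\dashrightarrow\cA'$ of quaternion Azumaya algebras at a point $x\in C(R)$ is an isomorphism away from $x$ that is \'etale locally induced by an inclusion of rank two bundles of colength one at $x$. Modifications of $\cA$ at $x$ correspond to points of the conic of $\cA|_x$.

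An $R$-point of $\Sht^r_\infty$ consists of legs $x_1,\dots,x_r\in C(R)$, a chain of modifications at these legs
\[
\cA_0\dashrightarrow\cA_1\dashrightarrow\cdots\dashrightarrow\cA_r={}^\tau\!\cA_0
\]
over $C_R$, and isomorphisms $\cA_i\otimes(F_v\widehat\otimes R)\cong B_v\widehat\otimes R$ for $v\in S$, compatible with the chain and with Frobenius. The group $G_S$ acts on $\Sht^r_\infty$, and we put $\Sht_U^r=[U_S\backslash\Sht^r_\infty]$. By Lang's theorem, this is the stack of shtukas for a twisted form of the stack of $\PGL_2$-bundles with level structure. It is a separated Deligne-Mumford stack, smooth of relative dimension $r$ over $C^r$.

If $|\Sigma|$ is even, then $\Sht^0_U$ is the usual double quotient for the quaternion algebra over $F$ ramified at $\Sigma$. If $|\Sigma|$ is odd, fix $\infty\in\Sigma$. Passing to sheaves of endomorphisms identifies the generic fiber of $\Sht^1_U$ with the curve of $\mathcal D$-elliptic sheaves with level structure at $\infty$, modulo the center. We use the following known fact, which is the Jacquet-Langlands correspondence in the even case, and is in \cite{Dri,LRS} and \cite[Part 1]{Qiu} in the odd case.
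\begin{itemize}
\item[(JL)] Compatibly with the action of $G_S$, the $\m$-part of $H_c^0(\Sht_U^0)$ is $(\pi^\B)^U$, and the $\m$-part of $H^1_c$ of the generic fiber of $\Sht^1_U$ is $(\pi^\B)^U\otimes\rho$.
\end{itemize}

Let $\nu:Y\to X$ be the double cover attached to $K_1$, and put $V=\nu^{-1}(C)$. Let $Z^r_\infty$ classify points of $\Sht^r_\infty$ with compatible embeddings $\co_V\to\cA_i$ that induce $\alpha_1$ at the places of $S$. Each modification is then given by an eigenline, that is, by a point $y_i\in V$ above $x_i$. By Lang's theorem, over each geometric component of $V^r$ the space $Z_\infty^r$ is either empty or a torsor under the compact groupoid $T_1(F)\backslash T_1(\A)/\prod_{v\notin S}T_1(\co_v)$.

We define $Z^r_U(\alpha_1)$ to be $\mathrm{vol}(T_1(\A)\cap U)$ times the pushforward to $\Sht^r_U$ of the fundamental class of $[(T_1(F_S)\cap U_S)\backslash Z^r_\infty]$. Its support is proper over $C^r$. The same definition applies to any embedding $\alpha$. If $U'\subset U$, then $Z^r_{U'}(\alpha)$ pushes forward to $Z^r_U(\alpha)$, and $Z^r_U(\alpha)$ pulls back to $\sum_{g\in U'\backslash U}Z^r_{U'}(g\alpha g^{-1})$. This is why $\I_r(\pi,f)$ is independent of $U$.

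\subsection{A smooth model}\label{ss:model}

We now construct a model over $Y^r$ that is adapted to $\alpha_1$. For $v\in S$, write $B_v=K_{1,v}\oplus j_0K_{1,v}$, where $j_0z=\bar zj_0$ and $j_0^2\in F^\times\cap\co_v$. Fix a uniformizer $t\in F$ at $v$ and a \emph{depth} $\delta\ge1$, and put $j=t^\delta j_0$.

On a small Zariski neighborhood $X_v$ of $v$, the order $\cR_v=\co_Y\oplus j\co_Y$ is Azumaya away from $v$. The group scheme $\mathcal G_v=\cR_v^\times/\mathbb G_m$ is smooth and affine, with connected fibers. Let $U(\delta)$ be the level with components $\mathcal G_v(\co_v)$ at the places of $S$. These components shrink to $T_1(\co_v)$ as $\delta\to\infty$.

Let $\mathcal B$ be the stack classifying a quaternion Azumaya algebra on $C_R$, a $\mathcal G_v$-torsor on $X_{v,R}$ for each $v\in S$, and identifications on the overlaps. By Tsen's theorem, $\mathcal B_{\bar k}$ is the stack of torsors under a smooth affine group scheme on $X_{\bar k}$. In particular, $\mathcal B$ is smooth.

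For $y\in Y(R)$ with image $x$, consider the suborder
\[
\cR_{v,y}=\co_Y\oplus j\co_Y(-y)\subset\cR_v .
\]
The group $\cR_{v,y}^\times/\mathbb G_m$ is the stabilizer of $[1:0]$ for the action of $\mathcal G_v$ on the projective line of $\cR_v\otimes_{\co_Y,y}R$. The orbit map $z_1+jz_2\mapsto[z_1(y):z_2(y)]$ is smooth. Its image is $\mathbb P^1$ where $x\ne v$, and is $\mathbb A^1$ where $x=v$.

Let $\Hk$ classify a point $y$, an object of $\mathcal B$, a modification of it at $x$ over $C$, and compatible reductions of the $\mathcal G_v$-torsors to these stabilizers. If $\varpi$ is a local equation for $y$, then
\begin{equation}\label{eq:conj}
\varpi(z_1+jz_2)\varpi^{-1}=z_1+jz_2\bar\varpi/\varpi
\end{equation}
carries $\cR_{v,y}$ isomorphically to $\cR_{v,\bar y}\subset\cR_v$. Thus twisting by the $T_1$-torsor of local equations for $y$ produces a second object of $\mathcal B$, which over $C$ is the modified algebra. Both resulting maps $\Hk\to\mathcal B\times Y$ are smooth of relative dimension one.

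Let $\cS^r\to Y^r$ be the stack of chains of $r$ points of $\Hk$ leading from an object of $\mathcal B$ to its Frobenius twist. Define $\cZ^r\to\cS^r$ in the same way, using Azumaya algebras with an embedding of $\co_V$, and using $T_1$ in place of $\mathcal G_v$ and the stabilizers. Finally, let $\cS^r(D)$ classify two points of $\cS^r$ with the same legs, together with compatible isogenies of divisor $D$ between the terms of their chains. Here an isogeny is given locally by a map of rank two bundles, up to twisting, whose determinant has divisor $D$.

\begin{proposition}\label{prop:model}\
\begin{enumerate}[(a)]
\item The stack $\cS^r$ is a separated Deligne-Mumford stack, smooth of relative dimension $r$ over $Y^r$. Its restriction to $V^r$ is $\Sht^r_{U(\delta)}\times_{C^r}V^r$.
\item The stack $\cZ^r$ is proper and \'etale over $Y^r$. Its restriction to $V^r$ pushes forward to $Z^r_{U(\delta)}(\alpha_1)$.
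\item The stack $\cS^r(D)$ is a local complete intersection, flat of relative dimension $r$ over $Y^r$, and proper over both factors. These correspondences define a self-adjoint action of $\sH$ on the direct image with compact supports of $\Lambda$ along $\cS^r\to Y^r$. The same holds for $\Sht_U^r\to C^r$, for any $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the standard consequence of the vanishing of the differential of Frobenius. If one projection of a self-correspondence of a smooth stack is smooth of relative dimension $d$, then the locus where this projection is the Frobenius twist of the other is a smooth Deligne-Mumford stack of dimension $d$. This also holds in families, and it gives the smoothness in (a). The description over $V^r$ follows from Lang's theorem.

Now let $R$ be a discrete valuation ring. At the generic point of the special fiber of $X_R$ all modifications are isomorphisms. A nonzero Frobenius-compatible section of an associated vector bundle has order $e$ there with $e=qe$, so that $e=0$. Hence a generic isomorphism between two $R$-points of $\cS^r$ extends over this point. It then extends everywhere, because $X_R$ is normal and the group schemes are affine. This proves separatedness.

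In (b), the stack $\cZ^r$ is the pullback of a Lang map along a map from $Y^r$. So over each geometric component it is empty or a torsor under the finite groupoid $T_1(F)\backslash T_1(\A)/\prod_vT_1(\co_v)$.

For (c) we follow \cite[\S5.3]{YZ1}. The projections are proper because isogenies are parametrized by Quot schemes. The stack of isogenies of a fixed degree, with divisor in $C$, is smooth. A simultaneous modification of the source and target at a point of $C$ is a pair of lines subject to one equation. So $\cS^r(D)$ is locally cut out by the number of equations that gives expected dimension $2r$.

To bound the dimension of a fiber, stratify the isogenies by the distances between source and target in the trees at the geometric points of $D$. A simultaneous modification changes the sum of these distances by some $e\in\{-2,0,2\}$. Those with a given $e$ form a union of smooth families of dimension at most $1+e/2$. The integers $e$ add up to zero along a Frobenius-periodic chain. By the first paragraph, the fibers of $\cS^r(D)\to Y^r$ have dimension at most $r$. Hence $\cS^r(D)$ is a local complete intersection and is flat over $Y^r$.

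The composite of $\cS^r(D)$ and $\cS^r(D')$ is a cycle of top dimension on $\cS^r(D+D')$. It is therefore determined over the generic point of $Y^r$. There the correspondences are finite \'etale and satisfy the relations of $\sH$.
\end{proof}

\subsection{Operations on cohomology}

To treat the boundary of $\cS^r$ together with its interior, fix $l\ge0$ geometric points of $Y\smallsetminus V$. Let $p:\cT^r\to C^r$ be the stack over $\bar k$ of Frobenius-periodic chains made of $r$ modifications at points of $C$, followed by $l$ points of $\Hk$ at the fixed points. We call the latter modifications \emph{frozen}. When $l=0$ we allow $\cT^r=\Sht^r_U$ for any $U$.

The morphism $p$ is smooth of relative dimension $r+l$. The frozen modifications are supported on $S$, so they commute with the others. We let $r$ vary within a fixed parity class, and consider the ind-constructible sheaves
\[
\cH_r=\cH^i_r=R^{i+r}p_!\Lambda,
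\]
on which $\sH$ acts. They carry the following standard operations \cite[\S\S3--4]{VLaf}. The constructions involve only the modifications over $C$, and so apply to $\cT^r$.

\smallskip
(H1) \emph{Permutations.} Forgetting $\cA_1,\dots,\cA_{r-1}$ is a small map, so $\cH_r$ is equivariant for the symmetric group. Write $s_{12}$, $s_{23},\dots$ for the transpositions.

\smallskip
(H2) \emph{Creation and annihilation.} The locus $\mathbb P\subset\cT^{r+2}$ where two consecutive modifications are inverse to each other is a $\mathbb P^1$-bundle over $\cT^r\times C$. It defines maps
\[
c:\cH_r\boxtimes\Lambda\to\cH_{r+2}|_{\rm diagonal},\qquad a:\cH_{r+2}|_{\rm diagonal}\to\cH_r\boxtimes\Lambda .
\]
We index these by the two legs involved. On the appropriate diagonals,
\[
a_{12}c_{12}=-2,\qquad s_{12}=1+c_{12}a_{12},\qquad a_{12}c_{23}=a_{23}c_{12}=1 .
\]
Indeed, in a fiber of $p$ the locus $\mathbb P$ is a family of $(-2)$-curves, $s_{12}$ is the reflection in it, and two adjacent such loci meet transversally.

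\smallskip
(H3) \emph{Partial Frobenii.} Dropping $\cA_0$ and appending ${}^\tau\!\cA_1$ defines a morphism $\Phi:\cT^r\to\cT^r$. It is a base change of the relative Frobenius of the two-dimensional family of first modifications, so it is finite, flat and radicial of degree $q^2$. Combining $\Phi^*$ with permutations gives commuting isomorphisms $\Phi_i:\Frob_i^*\cH_r\to\cH_r$, which are permuted by the symmetric group. The maps $c$ and $a$ commute with the $\Phi_i$ of the other legs. They carry the product of the $\Phi_i$ of their own two legs to $q$ times the Frobenius of $\Lambda$.

\smallskip
(H4) \emph{The Eichler-Shimura relation.} Suppose that the first leg lies over a closed point $u$ of degree $d$, and that no other leg does. Then, on the stalk of $\cH_r$,
\[
T_u=\Phi_1^d+q^d\Phi_1^{-d}.
\]
To see this, write $\cA_i=\End(\mathcal E_i)$ locally. The Hecke correspondence classifies the lines $L$ in the fiber of $\mathcal E_0$ at the first leg that the rank one map $\mathcal E_0\to\mathcal E_1\cong{}^{\tau^d}\mathcal E_0$ carries into ${}^{\tau^d}L$. Either $L$ is the kernel, or ${}^{\tau^d}L$ is the image. These two components are the graph of the partial Frobenius and its transpose.

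\smallskip
We also need a relation that holds when legs collide. Let $S_u$ be the endomorphism of the sheaf $\cH_r$ obtained by creating two legs at a geometric point over $u$, applying $-\Phi^d_i$ to one of them, and annihilating them. Wherever the first leg lies at that point, (H2) and (H3) give
\[
-\Phi_1^d=a_{23}\Phi_2^ds_{12}c_{23}=a_{23}\Phi_2^dc_{23}+a_{23}\Phi_2^dc_{12}=-S_u+q^d\Phi_1^{-d}.
\]
So at every closed point, a power of each $\Phi_i$ satisfies a monic quadratic equation whose coefficients are endomorphisms of the sheaf commuting with all the $\Phi_j$.

Call a product of points and copies of $C$ a \emph{coordinate subvariety} of $C^r_{\bar k}$. An irreducible closed subset that is stable under a power of each partial Frobenius is a coordinate subvariety. Indeed, if its $i$-th coordinate is not constant, then the $\Frob_i$-orbit of its generic point is dense in a curve in the $i$-th direction.

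\begin{lemma}\label{lem:injective}
Let $\mathcal F_r$ be ind-constructible sheaves on $C^r_{\bar k}$ with permutations, partial Frobenii, and maps $c$ and $a$ satisfying $a_{12}c_{23}=1$. Suppose that quadratic equations as above hold at all closed points. Then the specialization map from any closed point to the generic point is injective.
\end{lemma}

\begin{proof}
Let $b$ be a nonzero germ at a closed point $x$, viewed as a section over the strict henselization. Choose $d$ so that the $\Phi_i^d$ fix $x$ and satisfy the quadratic equations. All translates of $b$ by monomials in the $\Phi_i^d$ are obtained from finitely many of them by sums and by endomorphisms of the sheaf. So the union of their supports is closed. This union is stable under the $\Frob_i^d$, and so its components are coordinate subvarieties. Each component lies in the support of a translate of $b$, and hence in the support of $b$. Thus the support of any germ is a union of coordinate subvarieties.

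Suppose that the support of $b$ contains a coordinate subvariety $\{x_1\}\times Q$. We show that it contains $C\times Q$. Consider the germ $b'=c_{23}b$ at $(x_1,x_1,x_1,x_2,\dots)$. On the diagonal of the first two legs we have $a_{12}b'=1\boxtimes b$, since the two sides have the same germ. So the support of $b'$ contains the product of the diagonal of $C^2$ with $\{x_1\}\times Q$. By the first paragraph it contains $C^2\times\{x_1\}\times Q$, and in particular $C\times\{(x_1,x_1)\}\times Q$. On this last set $b'$ is $c_{23}(b\boxtimes1)$. Hence $C\times Q$ lies in the support of $b$.

Repeating this for each leg shows that $b$ has full support.
\end{proof}

The lemma applies to the $\cH_r$. It follows that $\sH$ commutes with all the operations above, as this can now be checked at generic points, where the legs avoid the Hecke correspondence.

\subsection{The isotypic part}

Fix a symplectic form $\epsilon$ on $\rho$, and let $e=e_1\otimes e_2-e_2\otimes e_1$ for a symplectic basis $e_1,e_2$.

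\begin{proposition}\label{prop:structure}
There are vector spaces $W^i$, independent of $r$, and isomorphisms
\[
(\cH^i_r)_\m\cong W^i\otimes\rho^{\boxtimes r}
\]
under which the permutations and partial Frobenii act only on $\rho^{\boxtimes r}$, and $c$ is tensoring with $e$. The subsheaf of $\cH^i_r$ killed by $\m$ maps isomorphically to $(\cH_r^i)_\m$. If $i>2l$, then $W^i=0$.
\end{proposition}

\begin{proof}
Assume $r\ge1$. The case $r=0$ follows because, by (H2), $\cH_0$ is a summand of a stalk of $\cH_2$.

\emph{Step 1: finiteness.} By Lemma \ref{lem:injective}, the stalks of $\cH_r$ at closed points embed in the generic stalk. Say that a Galois-stable subspace of the generic stalk is \emph{full} at a closed point if it lies in the stalk there. Let $\mathcal F\subset\cH_r$ be constructible, and let $P$ be the span of the generic stalks of all its translates by partial Frobenii.

Choose distinct closed points $u_1,\dots,u_r$ such that $\mathcal F$ is lisse along $u_1\times\cdots\times u_r$. Then $P$ is full there. By (H4), it is a module over $\Lambda[T_{u_1},\dots,T_{u_r}]$ generated by finitely many of the translates. So $P$ is full on a dense open set. The set where it is not full is stable under the partial Frobenii, and its closure is a union of proper coordinate subvarieties. Hence $P$ is full on $C'^r$ for some dense open $C'\subset C$, and it defines an ind-lisse sheaf there.

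Apply (H4) again, now at points of $C'^r$. We find that $P$ is stable under $\sH'=\Lambda[T_u:u\in C']$, and is finite over the subalgebra generated by any $r$ of these operators.

\emph{Step 2: the generic stalk.} Put $\m'=\m\cap\sH'$. Then $P/\m'^2P$ is a lisse sheaf of finite rank with partial Frobenii. By Drinfeld's lemma \cite[Lemma 3.3.2]{Xue1}, such a sheaf is a continuous representation of $\mathcal W^r$, where $\mathcal W$ is the Weil group of $C'$. Consider the action of one factor $\mathcal W$.

On $P/\m'P$ and on $\m'P/\m'^2P$, each $\Frob_u$ is killed by the characteristic polynomial of $\rho(\Frob_u)$, by (H4). Its eigenvalues are therefore $\ell$-adic units, so the action extends to $\pi_1(C')$. By Chebotarev, every $w\in\mathcal W$ is killed by the characteristic polynomial of $\rho(w)$. By \cite{BLR}, a representation with this property, for $\rho$ absolutely irreducible of rank two, is a direct sum of copies of $\rho$.

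The geometric cohomology group $H^1(C',\End\rho)$ has weights at least $1$. So $H^1(\mathcal W,\End\rho)$ is spanned by the degree homomorphism. Therefore $w$ acts on $P/\m'^2P$ as $\rho(w)\otimes(1+\deg(w)\,n)$ for an operator $n$ with $n^2=0$. By (H4), for $w=\Frob_u$ we have
\[
T_u=\lambda_\pi(T_u)+\deg(w)\,\big(\rho(w)-q^{\deg w}\rho(w)^{-1}\big)\otimes n .
\]
This must commute with $\mathcal W$. Choosing $u$ with $\rho(w)$ not scalar, we get $n=0$. Thus $\m'P=\m'^2P$, and $P_{\m'}=P/\m'P$ by Nakayama's lemma. This quotient is a sum of copies of $\rho^{\boxtimes r}$.

Letting $\mathcal F$ vary, we find that the generic stalk of $(\cH_r)_\m$ has the form $W_r\otimes\rho^{\boxtimes r}$.

\emph{Step 3: all stalks.} By Lemma \ref{lem:injective}, $(\cH_r)_\m$ embeds in the ind-lisse sheaf $\mathcal L_r=W_r\otimes\rho^{\boxtimes r}$ on $C^r$. By Step 1 the two sheaves agree at the generic point of every diagonal. So $c$ and $a$ extend to the $\mathcal L_r$. The quotients $\mathcal L_r/(\cH_r)_\m$ then satisfy the hypotheses of Lemma \ref{lem:injective}, the quadratic equations having scalar coefficients. Their generic stalks are zero, and so they vanish.

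By Schur's lemma, $c=c_W\otimes e$ and $a=a_W\otimes\epsilon$, and $s_{12}$ is an operator $s_W$ tensored with the interchange of two factors. The relation $s_{12}=1+ca$ on $\Sym^2\rho$ gives $s_W=1$, and on $\wedge^2\rho$ it gives $c_Wa_W=-1$. The relation $ac=-2$ gives $a_Wc_W=-1$. We use $c_W$ to identify all the $W_r$.

\emph{Step 4: the remaining claims.} By (H4), $\m$ kills $(\cH_r)_\m$. The $\sH$-module generated by $P$ is Noetherian, since $C\smallsetminus C'$ is finite. So some $h\in1+\m$ kills $\m P$, and $h\mathcal F$ is killed by $\m$. This proves the second claim.

For the last claim take $r=0$ or $r=1$. By dimension, the only case to exclude is $r=1$ and $i=2l+1$, when $\cH_r^i$ is the cohomology of top degree. On its stalk at a point of degree $d$, the operator $\Phi_1^d$ is $q^d$ times a permutation of connected components. Its eigenvalues have absolute value $q^d$, while those on $\rho$ have absolute value $q^{d/2}$.
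\end{proof}

Both $\rho$ and its quadratic twists are irreducible, so the cohomology of $\rho$ on $C$ and on $V$, with or without supports, is concentrated in degree $1$. The Leray spectral sequences therefore degenerate after localization at $\m$. For example,
\begin{equation}\label{eq:leray}
H^{2r+i}(V^r,Rp_!\Lambda)_\m=W^i\otimes H^1(V,\rho)^{\otimes r},
\end{equation}
and likewise with compact supports, or with $C$ in place of $V$.

Let $M_Y$ be the image of $H^1_c(V,\rho)\to H^1(V,\rho)$. After a Tate twist, the source has weights at most $0$ and the target has weights at least $0$, and $M_Y$ is the part of weight $0$ in each \cite{Del}. The space $M$ is the analogous image for $C$, and is a summand of $M_Y$. We write $\theta=q\,\Frob^{-1}$ on $M_Y$ as well.

Now take $\cT^r=\Sht^r_U$ with $r\equiv|\Sigma|\pmod 2$. By (JL) we have $W^0=(\pi^\B)^U$. We define $[Z^r_U(\alpha)]_\pi$ to be the image of the cycle class in $H^{2r}(C^r,Rp_!\Lambda)_\m$. The cup product on the subsheaf of $R^rp_!\Lambda$ killed by $\m$, together with Poincar\'e duality on $C^r$, pairs this group with $H^{2r}_c(\Sht^r_U)_\m$. It induces the intersection pairing on $W^0\otimes M^{\otimes r}$.

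\begin{lemma}\label{lem:pairing}\
\begin{enumerate}[(a)]
\item Let $\tilde z\in H^{2r}_c(\Sht^r_U)$ and $z\in H^{2r}(C^r,Rp_!\Lambda)$. For sufficiently divisible $h$, the number $\deg(h\tilde z\cup z)$ is the pairing of the localizations of $\tilde z$ and $z$.
\item The intersection pairing is the tensor product of the cup product pairing on $M^{\otimes r}$ with a pairing $b_U$ on $W^0$ that is independent of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
After applying an element of $1+\m$, both classes in (a) lie in the $r$-th step of the Leray filtration, and are represented there by classes with coefficients in the subsheaf killed by $\m$. The claim follows from the self-adjointness of $\sH$ and the multiplicativity of the spectral sequence.

Each $\Phi_i$ scales the fiberwise cup product by $q$. So on $W^0\otimes\rho^{\boxtimes r}$ this product has the form $b_r\otimes\epsilon^{\otimes r}$. Creation multiplies cup products by $-2$, while $\epsilon^{\otimes2}(e,e)=2$. Hence $b_{r+2}=-b_r$. Passing to $H^1(C,\rho)^{\otimes r}$ introduces the K\"unneth sign $(-1)^{r(r-1)/2}$, which also changes when $r$ increases by $2$. The two changes cancel.
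\end{proof}

\begin{remark}
If $\Sigma=\emptyset$, $U$ is maximal and $\pi$ is unramified, then Proposition \ref{prop:structure} and Lemma \ref{lem:pairing} hold with $C=X$, with the same proofs. Our pairing is then the $\pi$-part of the intersection pairing of cycles with proper support, as in \cite{HS}.
\end{remark}

\subsection{The Clifford relation}

Return to a general $\cT^r$. The Heegner-Drinfeld locus $Z^r\to\cT^r\times_{C^r}V^r$ is defined as in \S\ref{ss:shtukas} if $l=0$, and by restricting $\cZ^{r+l}$ otherwise. It is proper and \'etale over $V^r$. By \eqref{eq:leray} it has a class
\[
\zeta^r\in W^{2l}\otimes H^1(V,\rho)^{\otimes r}.
\]
Put $\zeta^r=0$ for $r$ outside the chosen parity class. Let $\sigma$ denote the involution of $Y/X$.

\begin{proposition}\label{prop:relation}
The class $\zeta^r$ lies in $W^{2l}\otimes M_Y^{\otimes r}$. There is a universal sign $\varepsilon$ such that the $\zeta^r$ are the components of a $W^{2l}$-valued $\theta$-trace on the Clifford algebra of $M_Y$, for the form $\frac\varepsilon2(m,\sigma m')$.
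\end{proposition}

\begin{proof}
The morphism $\Phi$ preserves $Z^r$, and has degree $q$ on it. As $\Phi$ is radicial of degree $q^2$, we get $\Phi^*[Z^r]=q[Z^r]$. By Proposition \ref{prop:structure}, $\Phi^*$ acts on \eqref{eq:leray} by
\[
n_1\otimes\cdots\otimes n_r\mapsto(-1)^{r-1}\Frob(n_r)\otimes n_1\otimes\cdots\otimes n_{r-1}.
\]
Iterating, we see that $\zeta^r$ is fixed by $(q^{-1}\Frob)^{\otimes r}$. By weights it lies in $W^{2l}\otimes M_Y^{\otimes r}$. Viewed as a multilinear form on $M_Y$, it satisfies
\begin{equation}\label{eq:cyclic}
\zeta^r(m_1,\dots,m_r)=(-1)^{r-1}\zeta^r(m_2,\dots,m_r,\theta m_1).
\end{equation}

Next we compute the effect of $s=s_{i,i+1}$. \'Etale locally, and up to a smooth factor, forgetting $\cA_i$ is the Grothendieck-Springer resolution for $\mathfrak{gl}_2$. The operator $s$ is induced by the fiber product of the two small resolutions. This fiber product is the blow-up along the codimension two locus $\mathbb P$ of (H2).

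The preimage of $\mathbb P$ in $Z^r$ is the smooth divisor $y_{i+1}=\bar y_i$, which is a copy of $Z^{r-2}\times V$. Near it, choose equations $u=w=0$ for $\mathbb P$, with $u=x_i-x_{i+1}$. On $Z^r$ we have $w=uw'$ for some function $w'$. So the pullback of $Z^r$ to the blow-up $uw_1=wu_1$ is given by $u(w_1-w'u_1)=0$, and has two reduced components. Under the second projection, one of them maps isomorphically to $Z^r$ with the two legs interchanged, and the other to the restriction of $\mathbb P$ to $Z^{r-2}\times V$. Therefore
\[
s[Z^r]=[Z^r]+c\big([Z^{r-2}]\times[\Gamma_\sigma]\big),
\]
where $\Gamma_\sigma\subset V^2$ is the graph of $\sigma$.

On \eqref{eq:leray}, the operator $s$ is minus the interchange of two factors, because they have odd degree. The class of $e$ along $\Gamma_\sigma$ is the bilinear form $\pm(m,\sigma m')$, with a sign that depends only on conventions. Hence
\[
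\zeta^r(\dots,m,m',\dots)+\zeta^r(\dots,m',m,\dots)=\varepsilon\,(m,\sigma m')\,\zeta^{r-2}(\dots).
\]
So the $\zeta^r$ define a linear form on the Clifford algebra, and by \eqref{eq:cyclic} it is a $\theta$-trace.
\end{proof}

\section{Intersection theory on the smooth model}

Let $f_S$ be a function on $G_S$ with regular support, left invariant under $T_1(\co_S)$. If the depth $\delta$ is large, then $f_S$ is left invariant under $U=U(\delta)$. Let $\cZ'$ be the pullback to $\cS^r|_{V^r}$ of the cycle
\[
\sum_{g\in U_S\backslash G_S}f_S(g)\,Z^r_U(g\alpha_2g^{-1}).
\]

\subsection{The intersection number}

\begin{lemma}\label{lem:closed}
If $\delta$ is sufficiently large, then the support of $\cZ'$ is closed in $\cS^r$.
\end{lemma}

\begin{proof}
Choose a generator $\beta$ of $K_2$ that is regular over $C$. For $g$ in the support of $f_S$ and $v\in S$, write
\[
g\alpha_2(\beta)g^{-1}=\beta_1+j_0\beta_2,\qquad\beta_1,\beta_2\in K_{1,v}.
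\]
Regularity means that $\beta_2$ is invertible. By compactness, $\beta_1$ and $\beta_2^{\pm1}$ are bounded independently of $g$ and $\delta$. Let $L$ be any field containing $\bar k$. Each element of $(\cR_v\widehat\otimes L)^\times$ has the form $z(1+jz')$. So for large $\delta$, conjugating by it multiplies $\beta_2$ by an element of $\co_{K_1,v}\widehat\otimes L$ whose norm is $1$ modulo $t$.

Let $R$ be a complete discrete valuation ring with algebraically closed residue field, and let $L$ be an algebraic closure of its fraction field. Consider an $R$-point of $\cS^r$ whose generic point lifts to the Heegner-Drinfeld locus of $g\alpha_2g^{-1}$. The support of $\cZ'$ is proper over $V^r$, so it suffices to show that no leg $y=y_i$ specializes to a point above some $v\in S$. Suppose that one does.

The element $\beta$ gives compatible sections of the algebras in the chain over the generic fiber of $C_R$. These extend over $C_R$, by the argument on orders used in Proposition \ref{prop:model}(a). Trivialize the $\cR_{v,y}^\times/\mathbb G_m$-torsor of the $i$-th modification over $\co_v\widehat\otimes R$. The $j_0$-coordinate of $\beta$ in $\cA_{i-1}$ is then $\beta_2u$ for some $u\in(\co_{K_1,v}\widehat\otimes R)[1/t]$. By the first paragraph, $u$ is integral over $L$ and its norm is $1$ modulo $t$. Hence $u$ is a unit of $\co_{K_1,v}\widehat\otimes R$.

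By \eqref{eq:conj}, the same reasoning for $\cA_i$ shows that $u\bar\varpi/\varpi$ is a unit. So $\varpi$ and $\bar\varpi$ define the same divisor, and $y=\bar y$. This is impossible, because the generic point of $y$ lies in $V$, where $\nu$ is \'etale.
\end{proof}

Fix such a $\delta$. The cycle $\cZ^r$ is proper and $\cZ'$ is closed, so for $h\in\sH$ we may define
\[
\I^{\cS}_r(h)=\deg\big(h[\cZ^r]\cup[\cZ']\big).
\]
Choose a function $f'_S$ with regular support that matches $f_S$.

\begin{proposition}\label{prop:intersection}
For all $h\in\sH$ and all $r$,
\[
\I^\cS_r(h)=(\log q)^{-r}\frac{d^r}{ds^r}\J(h,s)\Big|_{s=0}.
\]
\end{proposition}

\begin{proof}
We may take $h=f_D$, and $f_S$ to be the characteristic function of a coset $U_Sg$ of regular elements. After replacing $\alpha_2$ by its conjugate, we may assume $g=1$. By Lemma \ref{lem:closed}, the fiber product $\mathcal N$ of the two Heegner-Drinfeld loci with $\cS^r(D)$ lies over $V^r$. We will see that it is finite. As $\cS^r(D)$ is Cohen-Macaulay, the intersection number is then the length of $\mathcal N$, multiplied by $\mathrm{vol}(T_2(F_S)\cap U_S)$.

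Let $V_{12}\to V_3\to C$ be the \'etale covers attached to $K$ and $K_3$, and let $\tau_3$ be the involution of $V_{12}/V_3$. A point of $\mathcal N$ gives a chain of isogenies over $C_R$, each between an algebra with an embedding of $K_2$ and an algebra with an embedding of $K_1$. All these isogenies have the same invariant $\xi$. It is a function on $V_{3,R}$ with bounded poles, and it equals its Frobenius twist. So $\xi$ is locally constant with values in $K_3$. It is a unit, because it is the invariant of an element of $U_S$.

Fix $\xi$, and let $E$ be the divisor $\mathrm{div}(\xi)+D$ on $V_3$. We describe the isogenies as in \cite[\S\S4.2--4.3]{HS}. \'Etale locally on $C$, an isogeny is a $2\times2$ matrix of sections of line bundles. The divisors of its four entries form an effective divisor $E'$ on $V_{12,R}$, and \eqref{eq:inv} shows that $E'$ has norm $E$. Conversely, $\xi$ and $E'$ determine the matrix up to twisting, with no automorphisms. A simultaneous modification along two eigenlines fixes two entries, and moves a zero from one of the remaining entries to the other. Thus it replaces $E'$ by $E'-y+\tau_3y$ for a point $y$ of $E'$.

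Our chains of isogenies are therefore classified by the scheme $\mathcal N(E)$ of tuples $(E'_0,y_1,\dots,y_r)$ such that
\[
\Nm(E_0')=E,\qquad y_i\in E'_{i-1},\qquad E'_i=E'_{i-1}-y_i+\tau_3y_i,\qquad E'_r={}^\tau\!E'_0 .
\]
This scheme is finite.

It remains to add the level structures. On the punctured disc at $v\in S$, the algebra with its two embeddings is canonically the constant regular triple of invariant $\xi$, compatibly with Frobenius. So the level structures are constant, and they correspond to the orbits of $(T_1(F_S)\cap U_S)\times(T_2(F_S)\cap U_S)$ on the elements of $U_S$ with invariant $\xi$. These orbits are free. It follows that
\[
\I_r^\cS(f_D)=\sum_\xi O(\xi,f_S)\cdot\mathrm{length}\,\mathcal N(E).
\]

Let $n=\deg E$. Replacing a point $y$ by $\tau_3y$ is a finite flat self-correspondence $H$ of the smooth scheme $\Sym^nV_{12}$, over $\Sym^nV_3$. The scheme $\mathcal N(E)$ is the part above $E$ of the intersection of $H^r$ with the graph of Frobenius. By the trace formula \cite[Proposition A.12]{YZ1}, its length is the trace of $H^r\circ\Frob$ on the stalk at $E$ of the direct image of $\Lambda$.

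If $E=\sum n_xx$ over $\bar k$, this stalk is $\bigotimes_x\Sym^{n_x}(\Lambda\oplus\eta_x)$. The operator $H$ is the derivation induced by $\tau_3$, which acts by $1$ on $\Lambda$ and by $-1$ on $\eta_x$; compare \cite[\S\S5.1--5.2]{HS}. So the stalk is a sum of lines indexed by the decompositions $E=E_1+E_2$ over $\bar k$, and $H$ acts on such a line by $\deg E_1-\deg E_2$. Frobenius permutes these lines, and acts on a rational one by $\eta(E_2)$. Hence
\[
\mathrm{length}\,\mathcal N(E)=\sum_{E_1+E_2=E}\eta(E_2)(\deg E_1-\deg E_2)^r=(\log q)^{-r}\frac{d^r}{ds^r}\Xi(E,s)\Big|_{s=0}.
\]
By Lemma \ref{lem:FL}(a), $\Xi(E,s)=O(\xi,f_D,s)$. This completes the proof.
\end{proof}

\subsection{The contribution of the boundary}

Let $r_0=\mathrm{ord}_{s=1/2}L(\pi,s)$. By \eqref{eq:L}, this is the multiplicity of the eigenvalue $1$ of $\theta$ on $M$.

\begin{proposition}\label{prop:boundary}
If $r\le r_0$, then $\I_r^\cS(h)=\I_r(\pi,f_S)$ for sufficiently divisible $h$.
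\end{proposition}

\begin{proof}
Let $\varphi$ be the Frobenius of a finite extension of $k$ over which all points of $Y\smallsetminus V$ are rational. For a locally closed subset $Q\subset Y^r$ defined over this extension, $\varphi$ acts locally finitely on $H^i_c(\cS^r|_Q,\Lambda(r))_\m$. Write $\mathbb H^i(Q)$ for the generalized eigenspace with eigenvalue $1$. These groups satisfy excision.

Stratify $Y^r$ by specifying which legs lie in $Y\smallsetminus V$, and at which points. Over a stratum $Q\cong V^{r-l}$ with $l$ frozen legs, $\cS^r$ is the pullback of a stack $\cT^{r-l}$. By Proposition \ref{prop:structure},
\[
H_c^{2r+i}(\cS^r|_Q,\Lambda(r))_\m=W_Q^{2l+i}(l)\otimes H^1_c(V,\rho(1))^{\otimes(r-l)}.
\]
This vanishes for $i>0$. For $i=0$, every tensor factor has weights at most $0$ by \cite{Del}. Hence $\mathbb H^{2r}(Q)$ is the generalized $1$-eigenspace of $\varphi$ in $W_Q^{2l}(l)\otimes M_Y(1)^{\otimes(r-l)}$.

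Restrict a class on $Y^r$ to $Q$, forgetting the supports on $Q$, and then project each factor $H^1(V,\rho)$ to its summand $M_Y$. This defines a $\varphi$-equivariant map
\[
\res_Q:\mathbb H^{2r}(Y^r)\to\mathbb H^{2r}(Q).
\]
Let $Q_l\subset Y^r$ be the open union of the strata with at most $l$ frozen legs. On the image of $\mathbb H^{2r}(Q_l)$, the map $\res_Q$ is zero if $Q$ has more than $l$ frozen legs, and it is the excision map if $Q$ has exactly $l$. The excision maps in degree $2r$ are surjective, because $\mathbb H^{2r+1}(Q_{l-1})=0$. By induction on $l$ we obtain two facts.
\begin{enumerate}[(i)]
\item The map $\bigoplus_Q\res_Q$ is surjective.
\item A class killed by $\res_Q$ for every $Q\ne V^r$ comes from $\mathbb H^{2r}(V^r)$.
\end{enumerate}

Now let $Q\neq V^r$. Both $\cZ^r$ and $\cS^r$ are smooth over $Y^r$, so $\res_Q[\cZ^r]$ is the class $\zeta^{r-l}$ of Proposition \ref{prop:relation}. By Proposition \ref{prop:clifford}(a) it has the form $w_Q\otimes z^{r-l}$, where $z$ is a $\theta$-trace for $M_Y$. This class and $z^{r-l}$ are both fixed by $\varphi$. So either the class is zero, or $w_Q$ is fixed by $\varphi$ too. As $M$ is a summand of $M_Y$, the eigenvalue $1$ has multiplicity at least $r_0>r-l$ on $M_Y$. Proposition \ref{prop:clifford}(c) now shows that
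\[
\res_Q[\cZ^r]\in(\varphi-1)\,\mathbb H^{2r}(Q).
\]

By (i), there is a $w\in\mathbb H^{2r}(Y^r)$ with $\res_{V^r}w=0$ such that $[\cZ^r]-(\varphi-1)w$ is killed by $\res_Q$ for all $Q\neq V^r$. By (ii),
\[
[\cZ^r]=\tilde z+(\varphi-1)w,
\]
where $\tilde z$ has compact support over $V^r$. Applying $\res_{V^r}$, we see that the pushforward of $\tilde z$ to $\Sht^r_U$ is a lift of $[Z^r_U(\alpha_1)]_\pi$ to compact supports.

After multiplying by a suitable element of $1+\m$, the last display lifts to an identity in $H^{2r}_c(\cS^r,\Lambda(r))$. The class $[\cZ']$ is fixed by $\varphi$, so it pairs to zero with the image of $\varphi-1$. For sufficiently divisible $h$, the number $\I_r^\cS(h)$ is therefore the cup product of $h\tilde z$ with $[\cZ']$ over $V^r$. By the projection formula and Lemma \ref{lem:pairing}(a), this is $\I_r(\pi,f_S)$.
\end{proof}

\section{Completion of the proofs}

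\subsection{The proof of Theorem \ref{thm:C}}

Apply Proposition \ref{prop:relation} with $l=0$. Pushing forward from $V^r$ to $C^r$ amounts to restricting multilinear forms along $\nu^*:M\to M_Y$, and $(\nu^*m,\sigma\nu^*m')=2(m,m')$. So, for any $\alpha$, the classes $[Z_U^r(\alpha)]_\pi$ are the components of a $(\pi^\B)^U$-valued $\theta$-trace on the Clifford algebra of $M$, for the form $\varepsilon(m,m')$. This algebra does not depend on $\alpha$. We normalize the sign of the cup product on $M$ so that $\varepsilon=1$. This changes the pairing on $M^{\otimes r}$ by a sign depending only on the parity of $r$, which we absorb into $b_U$.

Let $z_\pi$ be the generator given by Proposition \ref{prop:clifford}(b). By part (a) of that proposition, $[Z^r_U(\alpha)]_\pi=w_U(\alpha)\otimes z^r_\pi$, with $w_U(\alpha)$ independent of $r$. By \eqref{eq:L}, with $t=s\log q$, we have $\langle z_\pi^r,z_\pi^r\rangle=\sL_r(\pi)$. The last claim of the theorem is Lemma \ref{lem:pairing}(b). \qed

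\subsection{The proof of Theorem \ref{thm:A}}

Enlarge $S$ so that $f$ and $f'$ are the unit functions outside $S$. By Theorem \ref{thm:C},
\[
\I_r(\pi,f)=\sL_r(\pi)\,\kappa(f),\qquad
\kappa(f)=\sum_{g\in U\backslash\G}f(g)\,b_U\big(w_U(\alpha_1),w_U(g\alpha_2g^{-1})\big),
\]
and $\kappa(f)$ does not depend on $r$. By the functional equation, $\sL_r(\pi)=0$ unless $r\equiv r_0\pmod2$. So if $r_0\not\equiv|\Sigma|\pmod 2$, both sides of the theorem vanish. Assume from now on that $r_0\equiv|\Sigma|\pmod2$. We must show that $\kappa(f)=\J^\natural(\pi,f')$.

Suppose first that $f_S$ and $f'_S$ have regular support. Averaging $f_S$ on the left by $T_1(\co_S)$ changes neither $\kappa(f)$ nor the orbital integrals, so we may assume that $f_S$ is invariant. Take $r=r_0$, and take $h$ sufficiently divisible. Propositions \ref{prop:boundary}, \ref{prop:intersection} and \ref{prop:spectral} give
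\[
\sL_{r_0}(\pi)\,\kappa(f)=\I^\cS_{r_0}(h)
=(\log q)^{-r_0}\frac{d^{r_0}}{ds^{r_0}}\Big(\sL(\pi,\tfrac12+2s)\,u(s)\Big)\Big|_{s=0}
=\sL_{r_0}(\pi)\,\J^\natural(\pi,f').
\]
Since $\sL_{r_0}(\pi)\ne0$, the claim follows in this case.

In general, the vectors $w_U(\alpha_i)$ are compatible under pushforward as $U_S$ shrinks. So they define a $T_i(F_S)$-invariant element of $\varprojlim(\pi^\B_S)^{U_S}$, that is, an invariant linear form on the contragredient of $\pi_S^\B$. Thus $\kappa$ is a distribution of the kind considered in Lemma \ref{lem:integrable}, and so is $\J^\natural(\pi,\cdot)$. Both are given by locally integrable functions, which are equivariant under the relevant pairs of tori. The non-regular loci have measure zero. Integrating along the fibers of $\inv$, we obtain absolutely convergent expansions
\[
\kappa(f)=\int O(\xi,f_S)\,\psi(\xi)\,d\xi,\qquad
\J^\natural(\pi,f')=\int O(\xi,f'_S,0)\,\psi'(\xi)\,d\xi
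\]
over the trace one units of $K_3\otimes F_S$.

By the case already proved, $\psi=\psi'$ almost everywhere on the open set of regular invariants of $G_S$. If $f$ and $f'$ match, then their orbital integrals agree on this set and vanish outside it. Hence $\kappa(f)=\J^\natural(\pi,f')$. \qed

\subsection{The proof of Theorem \ref{thm:B}}

Let $f$ and $f'$ be the characteristic functions of $U$ and of $Ub^{-1}$. Translating by $b_v$ amounts to using the columns of $b_v$ as the basis of $K_{3,v}$. So if $v\nmid N$, Lemma \ref{lem:FL} shows that $f_v$ matches $\eta_v(\dd)f'_v$. If $v\mid N$, then $\eta_v$ is trivial, all four tori are diagonal in this basis, and both invariants are given by \eqref{eq:inv}. So $f_v$ matches $f_v'$.

Each $\dd_v$ is generated by an element of trace zero, and the elements of trace zero in $K_3$ form a line over $F$. Hence $\dd$ is generated by an idele in $K_3^\times\A^\times$, and $\prod_v\eta_v(\dd)=1$.

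The space $\pi^U$ is spanned by $\phi$, so Theorem \ref{thm:A} gives
\[
\big\langle [Z^r_U(\alpha_1)]_\pi,[Z^r_U(\alpha_2)]_\pi\big\rangle=\sL_r(\pi)\,\frac{\sP_0^\natural(\phi)\,\sP_3(\overline{\pi(b)\phi},\eta)}{\langle\phi,\phi\rangle_{\rm Pet}} .
\]
Let $g_X$ be the genus of $X$. The Hecke integral $\sP_0(\phi,s)$ of the newform is a constant multiple of $q^{(4g_X-4)s}L(\pi,\frac12+2s)$, and $\dim M=4g_X-4+\deg N$. Therefore
\[
q^{s\deg N}\sP_0(\phi,s)=\sP_0^\natural(\phi)\,\sL(\pi,\tfrac12+2s),
\]
and the theorem follows. \qed

\begin{thebibliography}{Xue20b}

\bibitem[Bie26]{Bie} P.~Bieker, \emph{A higher Gross-Zagier type formula for moduli of shtukas at deeper level}, arXiv:2607.07531.

\bibitem[BLR91]{BLR} N.~Boston, H.~W.~Lenstra, and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris \textbf{312} (1991).

\bibitem[Del80]{Del} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

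\bibitem[Dri77]{Dri} V.~Drinfeld, \emph{Elliptic modules II}, Mat. Sb. \textbf{102} (1977).

\bibitem[GKZ87]{GKZ} B.~Gross, W.~Kohnen, and D.~Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. \textbf{278} (1987).

\bibitem[HS19]{HS} B.~Howard and A.~Shnidman, \emph{A Gross-Kohnen-Zagier formula for Heegner-Drinfeld cycles}, Adv. Math. \textbf{351} (2019).

\bibitem[Jac86]{Jac} H.~Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'ENS \textbf{19} (1986).

\bibitem[Laf02]{LLaf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[Laf18]{VLaf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[LZ18]{LZ} V.~Lafforgue and X.~Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, preprint, 2018.

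\bibitem[LRS93]{LRS} G.~Laumon, M.~Rapoport, and U.~Stuhler, \emph{$\mathcal D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. \textbf{113} (1993).

\bibitem[Li19]{Li} H.~Li, \emph{A Gross-Kohnen-Zagier type formula for moduli of shtukas with Iwahori level structures}, arXiv:1904.11479.

\bibitem[LW25]{LW} S.~Liu and Z.~Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.

\bibitem[Qiu22]{Qiu} C.~Qiu, \emph{The Gross-Zagier-Zhang formula over function fields}, Math. Ann. \textbf{384} (2022); arXiv:1903.02092.

\bibitem[Wal85]{Wal} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985).

\bibitem[Wan25]{Wan} Z.~Wang, \emph{Special cycle on shtukas and categorical trace}, arXiv:2509.05526.

\bibitem[Xue20a]{Xue1} C.~Xue, \emph{Finiteness of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020); arXiv:1811.09513.

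\bibitem[Xue20b]{Xue2} C.~Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[YZZ13]{YZZ} X.~Yuan, S.~Zhang, and W.~Zhang, \emph{The Gross-Zagier formula on Shimura curves}, Ann. of Math. Studies 184, Princeton, 2013.

\bibitem[YZ17]{YZ1} Z.~Yun and W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. \textbf{186} (2017).

\bibitem[YZ19]{YZ2} Z.~Yun and W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions (II)}, Ann. of Math. \textbf{189} (2019).

\end{thebibliography}

\end{document}
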